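\documentclass[10pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem{coroA}[theoA]{Corollary}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{subsection}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}\newcommand{\B}{\mathbf B}\newcommand{\one}{\mathbf 1}
\newcommand{\OO}{\mathscr O}\newcommand{\X}{\mathscr X}\newcommand{\Y}{\mathscr Y}
\newcommand{\cP}{\mathscr P}\newcommand{\cQ}{\mathscr Q}\newcommand{\cR}{\mathscr R}
\newcommand{\cL}{\mathcal L}\newcommand{\cE}{\mathcal E}\newcommand{\bL}{\mathbf L}
\newcommand{\bal}{\boldsymbol\alpha}\newcommand{\bchi}{\boldsymbol\chi}
\newcommand{\fm}{\mathfrak m}\newcommand{\tq}{\mathsf q}\newcommand{\hk}{\mathsf t}
\newcommand{\vpi}{\varpi}\newcommand{\Up}{\mathrm U}\newcommand{\GL}{\mathrm{GL}}
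\newcommand{\pr}{\operatorname{pr}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ns}{\mathrm{ns}}\newcommand{\spl}{\mathrm{sp}}

\title[The $p$-adic Gross--Zagier formula for all characters]{The $p$-adic Gross--Zagier formula on Shimura curves\\ for all CM fields and all characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a $p$-adic Gross--Zagier formula for a potentially ordinary modular abelian variety over a totally real field, for every CM extension and every finite order character of root number $-1$. The primes above $p$ may be split, inert or ramified, and any of them may be exceptional. If $r$ places of the CM field are exceptional, the Rankin--Selberg $p$-adic $L$-function vanishes to order at least $r+1$. Its term of degree $r+1$, in all the cyclotomic and anticyclotomic variables, is the extended regulator of Heegner points.
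\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The main result of this paper is Theorem \ref{A} below. It extends Disegni's $p$-adic Gross--Zagier formula \cite[Theorem B]{D1}, which requires that the primes above $p$ split in the CM field and that the character be non-exceptional. We assume neither. We state the result first, and discuss earlier work in \S\ref{history}.

\subsection{Heegner points}
Let $F$ be a totally real field. Let $A/F$ be a simple modular abelian variety of $\GL_2$-type, with $M=\mathrm{End}^0(A)$. Fix an isomorphism $\C\cong\overline\Q_p$ and an embedding of $M$ in this field, inducing a prime $\mathfrak p$. We write $L$ for a sufficiently large finite extension of $M_{\mathfrak p}$. Let $\sigma$ be the automorphic representation of $A$ and $\omega$ its central character.

Let $E/F$ be a CM extension, with character $\eta$ and norm $N$. Let $\chi$ be a finite order Hecke character of $E$ such that
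$$\omega\cdot\chi|_{\A^\times}=1,\qquad \varepsilon(1/2,\sigma_E\otimes\chi)=-1 .$$
The local root numbers determine an incoherent quaternion algebra $\B\supset E_\A$, with Shimura curves $X_U$, Jacobians $J_U$, and a representation $\pi=\varinjlim\Hom^0(J_U,A)$. As in \cite[\S1.1]{D1}, for $f_1\in\pi$ and $f_2\in\pi^\vee$ we have Heegner points $P(f_1,\chi)\in A(\chi)$ and $P^\vee(f_2,\chi^{-1})\in A^\vee(\chi^{-1})$, and a product $Q(f_1,f_2,\chi)$ of local toric integrals. The functional $Q$ is nonzero. Put
$$\Lambda(\chi')=\frac{\pi^{2[F:\Q]}|D_F|^{1/2}L(1/2,\sigma_E\otimes\chi')}{2L(1,\eta)L(1,\sigma,\mathrm{ad})},\qquad \Lambda'(\chi)=\frac{d}{ds}\Lambda(\chi|\cdot|_E^s)\Big|_{s=0}.$$
With the constant $c_E\in\Q^\times$ of \cite[(1.1.4)]{D1} and heights normalised over $F$, the formula of Yuan--Zhang--Zhang \cite{YZZ} is
\begin{equation}\label{yzz}
\langle P(f_1,\chi),P^\vee(f_2,\chi^{-1})\rangle_{\rm NT}=\frac{c_E}{2}\,\Lambda'(\chi)\,Q(f_1,f_2,\chi).
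\end{equation}

\subsection{The $p$-adic $L$-function}
Assume that $A$ has potentially $\mathfrak p$-ordinary (good or semistable) reduction at every $v|p$. Let $\alpha_v$ be the unit character of $\sigma_v$. Disegni's function $L_p=L_{p,\alpha}(\sigma_E)$ \cite[Theorem A]{D1} is analytic near $\chi$, and at finite order characters
$$L_p(\chi')=\prod_{v|p}Z_v^\circ(\chi'_v)\cdot\Lambda(\chi'),\qquad
Z_v^\circ(\chi'_v)=\frac{\zeta_{F,v}(2)L(1,\eta_v)^2}{L(1/2,\sigma_{E,v}\otimes\chi'_v)}\prod_{w|v}\int_{E_w^\times}\chi'_w(t)\alpha_v(Nt)\psi_v(\Tr t)\,dt .$$
Here $\psi_v$ is a fixed additive character and $dt$ is the additive measure. For a continuous homomorphism $\lambda\colon E^\times\backslash E_\A^\times\to\Q_p$, let $\mathrm d^nL_p(\chi;\lambda)$ be the coefficient of $s^n$ in $L_p(\chi e^{s\lambda})$.

A place $w|v|p$ of $E$ is \emph{exceptional} if $\chi_w\cdot\alpha_v\circ N=1$. Then $\sigma_v=\mathrm{St}\otimes\alpha_v$, and every place above $v$ is exceptional. Let $W$ be the set of exceptional places, $r=|W|$, and $\Sigma$ the set of places of $F$ below $W$. We write $W=W^\spl\sqcup W^\ns$ and $\Sigma=\Sigma^\spl\sqcup\Sigma^\ns$ for the split and non-split parts, and we identify $W^\ns$ with $\Sigma^\ns$. The algebra $\B$ ramifies at $v|p$ exactly when $v\in\Sigma^\ns$.

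The function $Z_v^\circ(\chi_vX^{v\circ N})$ vanishes at $X=1$ to order the number of exceptional places above $v$. Let $Z_v^\dagger$ be its first nonzero Taylor coefficient, so that $Z_v^\dagger=Z_v^\circ(\chi_v)$ if $v\notin\Sigma$. Put $Z^\dagger=\prod_{v|p}Z_v^\dagger$.

\subsection{$p$-adic Gross--Zagier formula}

\subsubsection*{The extended regulator}
Let $\langle\,,\rangle_\lambda$ be the canonical $p$-adic height pairing \cite{N1} on $A(\chi)\times A^\vee(\chi^{-1})$, normalised over $E$. For $\lambda=\ell\circ N$ it is twice the pairing of \cite{D1}.

If $v\in\Sigma$, there are uniformisations $A(\overline F_v)=\Hom(Y',\overline F_v^\times)/Y$ and $A^\vee(\overline F_v)=\Hom(Y,\overline F_v^\times)/Y'$. They come from a period pairing $Y\times Y'\to\overline F_v^\times$, whose valuation is positive definite with respect to a polarisation. Choose bases of the lines $Y\otimes_ML$ and $Y'\otimes_ML$, and let $\tq_v\in\overline F_v^\times\otimes L$ be their pairing. At $w|v$, a point $P$ has a unique lift $u_wP\in\overline F_v^\times\otimes L$ of valuation zero. We extend homomorphisms $a,b\colon E_w^\times\to L$ to $\overline F_v^\times$ by normalised norms, and put
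$$\cL_w=\frac{\lambda_w(\tq_v)}{[E_w:F_v]\,v(\tq_v)},\qquad [P,P']_w(a,b)=\frac{a(u_wP)\,b(u_wP')}{[E_w:F_v]\,v(\tq_v)} .$$
Neither depends on the bases. Define
$$\cR_\lambda(P,P')=\prod_{w\in W}\cL_w\cdot\langle P,P'\rangle_\lambda-\sum_{w\in W}\ \prod_{w'\ne w}\cL_{w'}\cdot[P,P']_w(\lambda_w,\lambda_w).$$
Up to the displayed denominators, this is the determinant of the extended height pairing of \cite{MTT}, \cite[\S7.14]{N1} on the two points and the $r$ periods.

\subsubsection*{The formula}
\begin{theoA}\label{A}
Suppose that $A$ has potentially $\mathfrak p$-ordinary reduction at every $v|p$ and that $\varepsilon(1/2,\sigma_E\otimes\chi)=-1$. Then $L_p$ vanishes at $\chi$ to order at least $r+1$, and for all $\lambda$, $f_1\in\pi$, $f_2\in\pi^\vee$,
$$\cR_\lambda\big(P(f_1,\chi),P^\vee(f_2,\chi^{-1})\big)=c_E\cdot(Z^\dagger)^{-1}\cdot\mathrm d^{r+1}L_p(\chi;\lambda)\cdot Q(f_1,f_2,\chi).$$
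\end{theoA}

When $r=0$ and every $v|p$ splits, this is \cite[Theorem B]{D1}, with the factor of $2$ corrected as in \cite{D2}. We do not assume that any height or $\cL$-invariant is nonzero. Nor do we prove that the regulator is nonzero.

\subsection{Application}
\begin{coroA}\label{B}
Let $A/F$ be a modular elliptic curve, potentially ordinary at every $v|p$, and let $E/F$ be any CM extension with $\mathrm{ord}_{s=1}L(A_E,s)=1$. If $P\in A(E)$ has infinite order, then for all $\lambda$
$$\mathrm d^{r+1}L_p(\one;\lambda)=Z^\dagger\cdot\frac{\Lambda'(\one)}{2\langle P,P\rangle_{\rm NT}}\cdot\cR_\lambda(P,P).$$
\end{coroA}

Indeed $A(E)_\Q$ is spanned by a Heegner point \cite{N3}, so it suffices to divide Theorem \ref{A} by \eqref{yzz}. The corollary is the leading term formula in the multi-variable $p$-adic Birch and Swinnerton-Dyer conjecture of \cite{D4} for $A_E$, with the automorphic period in place of the N\'eron period.

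\subsection{History and related work}\label{history}

\subsubsection*{Non-exceptional characters}
The first formula is Perrin-Riou's \cite{PR}. After \cite{D1}, Disegni treated non-split primes in \cite{D2} and Hida families in \cite{D3}; corrections to those papers impose additional restrictions at $p$. These formulas compute a first derivative, which is zero in our situation as soon as $r>0$. For non-ordinary forms over $\Q$, which we do not consider, see \cite{Kob,BN}.

\subsubsection*{Exceptional characters}
In rank zero, the conjecture of \cite{MTT} was proved by Greenberg--Stevens \cite{GS}; see \cite{Sp,BDJ} for totally real fields. In rank one, Venerucci \cite{Ven} proved a formula for elliptic curves over $\Q$ using Kato's classes. Building on it, Disegni \cite[Theorem B]{D4} obtained Corollary \ref{B} for $F=\Q$, assuming that the discriminant of $E$ is prime to $p$ and to the conductor and, if $r>0$, further conditions including $p\ge5$ and a second multiplicative prime. Derivatives in the self-dual directions are studied in \cite{BD98,BD07,BG,Cas,Mol,HM}. Local heights on $p$-adically uniformised curves are computed in \cite{Wer,BH}.

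\subsection{Outline of proofs and organisation of the paper}
\subsubsection*{Improved functions (\S\S\ref{s2}--\ref{s3})}
We let $\sigma$ vary in its Hida family. Following \cite{GS,BDJ}, we remove Euler factors along suitable subspaces, and obtain a function $\bL_\Omega$ for each $\Omega\subset W$. Its term of degree $|\Omega|+1$ is determined by the functions for smaller sets together with its first order behaviour in the cyclotomic variable.

\subsubsection*{Kernel identity (\S\S\ref{s4}--\ref{s5})}
That behaviour is given by a Waldspurger or a Gross--Zagier formula on a quaternion algebra depending on $\Omega$. Away from $p$ we use the computations of \cite{YZZ}, written with Jacquet's orbital integrals \cite{Jac}. At $p$ we use Perrin-Riou's norm argument where it applies. At the other places where the algebra splits, we take traces in both variables. Where it ramifies, the local height matches a term of the analytic kernel.

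\subsubsection*{Leading terms (\S\S\ref{s6}--\ref{s7})}
We compute the leading terms of big Heegner classes, constructed as in \cite{How,Fou,D3}. The link with points of Mumford curves is an idea of Bertolini--Darmon \cite{BD98,BD07}, and the use of local duality follows \cite{Ven,Cas}. An induction on $\Omega$ concludes.

\subsection{Notation and first reductions}\label{red}
We write $T$ for the torus $E^\times$, $q$ for reduced norms, $\vpi$ for a uniformiser, and $a(y)=\mathrm{diag}(y,1)$. A superscript $c$ denotes composition with the conjugation of $E$. Modular curves are compactified.

Theorem \ref{A} is unchanged when $(\sigma,\chi)$ is replaced by $(\sigma\otimes\rho,\chi\cdot\rho^{-1}\circ N)$, for $\rho$ totally even of finite order. By Grunwald--Wang we may therefore assume that
$$\alpha_v=1,\quad\chi_v=1,\quad\omega_v=1\qquad(v\in\Sigma).$$
By multiplicity one it suffices to treat one pair $f_1,f_2$ with $Q=Q(f_1,f_2,\chi)\neq0$. We fix one, and call the two Heegner points $P$ and $P'$.

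For $v=w\bar w\in\Sigma^\spl$, fix $\vartheta_v\in E^\times$ of norm one whose divisor is a nonzero multiple of $w-\bar w$, and view it in $E_w=F_v$. Its norm to $\Q_p$ has nonzero valuation and complex absolute value $1$, so the cyclotomic logarithm does not kill it.

Every $\lambda$ is a sum $\ell\circ N+z$ with $z$ trivial on $\A^\times$, and the theorem is a polynomial identity in $\lambda$. We may thus fix $\ell$ with values in $\Z_p$, ramified at every $v|p$, and with $\ell_v(\vartheta_v)\ne0$ for $v\in\Sigma^\spl$. From now on
$$\lambda=s\,\ell\circ N+z,\qquad \ell_w=\ell_v\circ N .$$

\section{$p$-adic modular forms}\label{s2}

\subsection{Hida theory}
We identify a Hilbert modular form of parallel weight $k$ with its reduced $q$-expansion $g(y)$, $y\in\A^{\infty,\times}$. This is $|y|^{-k/2}$ times its finite Kirillov function, translated by the different. Local Kirillov models are normalised in the same way.

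Fix a finite set $S$ of at least two finite places not above $p$, containing all those where $F/\Q$, $E$, $\B$, $\sigma$ or $\chi$ ramifies. The other finite places not above $p$ are called \emph{good}. Complete, for the supremum norm, the cusp forms of weight $2$, character $\omega$ and level $K_1(\mathfrak n)K_1^1(p^\infty)$, where $\mathfrak n$ is sufficiently divisible and supported on $S$. Let $\mathbf S$ be the subspace of forms supported on $y_S\in\OO_S^\times$.

For $v|p$ put $\Up_vg(y)=g(\vpi_vy)$. The ordinary projector $e$ kills $g$ if $g(p^ny)\to0$ for all $y$, where $p$ is placed in $F_p^\times$. The \emph{weight} of $g$ is its character under translation by $\OO_{F,p}^\times$.

\begin{prop}[Hida]\label{hida}
The dual of $e\mathbf S$ is a Hecke algebra $\mathbf h$, finite over $\OO_L[[\OO_{F,p}^\times]]\otimes L$, with classical fibres at finite order weights. It is \'etale at $(\sigma,\alpha)$. Let $\bal_v\colon F_v^\times\to\mathbf h^\times$ give the action of translations. Near $(\sigma,\alpha)$ there is a deformation $\mathbf V$ of $V_{\mathfrak p}A$ whose restriction to $v|p$ is an extension of $\omega_v\bal_v^{-1}$ by $\bal_v(1)$.
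\end{prop}
\begin{proof}
Duality, finiteness, torsion-freeness, control and $\mathbf V$ are in \cite{H1,H2,H3}; see also \cite[\S3]{D3}. The classical generalised eigenspace of $(\sigma,\alpha)$ in $\mathbf S$ is a line. So the completed local ring of $\mathbf h$ is a quotient of that of the weight space. They are equal, because a family through $\sigma$ of minimal tame level, depleted at $S$, lies in $\mathbf S$.
\end{proof}

\subsection{The space of deformations}
Adjoin to $\mathbf h$ the Iwasawa algebras of the anticyclotomic $\Z_p^{[F:\Q]}$-extension and of the image of $\ell$. Let $\X$ be a small Zariski neighbourhood of the \emph{origin} $(\sigma,\chi,\one)$ in the resulting spectrum. It carries characters
$$\bal_v,\qquad\bchi=\chi e^z,\qquad\nu=e^{s\ell},\qquad\mu_w=\bchi_w\cdot\bal_v\circ N .$$
Let $\fm$ be the maximal ideal at the origin, and let $m_w$ be the linear term of $\log\mu_w$. Then $s$ and the $m_w|_{\OO_w^\times}$, $w|p$, form a system of coordinates.

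A point is \emph{classical} if its weight, $\bchi$ and $\nu$ have finite order. A bounded family $g$ of forms in $\mathbf S$, of weight $\bal$, defines a function $\pr(g)$ on $\X$. Its value at a classical point is the coefficient in $eg$ of the corresponding normalised eigenform.

Let $\Omega\subset W$. Choose signs $\epsilon_w$ for $w\in W-\Omega$, with $\epsilon_w=+1$ if $w$ is split. Let $\X_\Omega^\epsilon$ be the component through the origin of the locus where
$$\mu_w\cdot\nu^{\epsilon_w}\circ N\ \text{ is unramified for all }w\in W-\Omega .$$
For non-split $w$, this says that $\bchi_w=1$ and that $\bal_v\nu_v^{\epsilon_w}$ is unramified. We identify the completions of these spaces, for varying $\epsilon$, through the remaining coordinates. The locus $\Y_\Omega=\X_\Omega^\epsilon\cap\{s=0\}$ is independent of $\epsilon$. Classical points are dense in all of these spaces. We always write
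$$\Xi=\Omega\cap W^\ns,\qquad k=|\Sigma^\spl| .$$

\begin{lemm}\label{gs}
Let $v\in\Sigma$. The linear term of $\log\bal_v(\tq_v)$ is zero, and $\bal_v=1$ on the locus where it is unramified.
\end{lemm}
\begin{proof}
This is the argument of \cite{GS}. Let $I$ be the ideal generated by the values of $\bal_v-1$. The class $\tq_v\in H^1(F_v,L(1))$ lifts to a class with coefficients in $\bal_v^2(1)$, namely that of $\mathbf V$. The obstruction to lifting from modulo $I$ to modulo $\fm I$ is the cup product with $\log\bal_v^2$. By local reciprocity, $\log\bal_v(\tq_v)\in\fm I$. Since $v(\tq_v)\ne0$, Nakayama's lemma shows that $I$ is generated by the values on units.
\end{proof}

We regard $\cL_w$ as a linear form in $(s,z)$. For non-split $w$ it is a multiple of $s$. For split $w$, at $s=0$ we have $\cL_w=m_w(\tq_v)/v(\tq_v)=-\cL_{\bar w}$.

\begin{lemm}\label{nonzero}
Let $w|v$ belong to $W^\spl$.
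\begin{enumerate}
\item If $\Omega$ contains a place not above $v$, then $\cL_w\ne0$ on $\Y_\Omega$.
\item We have $\cL_w\ne0$ on $\X^\epsilon_{\{\bar w\}}$.
\end{enumerate}
\end{lemm}
\begin{proof}
In both cases we choose $(s,z)$ with $\lambda_w$ unramified, and adjust the weights to lie in the given space. Then $\cL_w$ is a nonzero multiple of $\lambda_w(\vartheta_v)$. The product formula gives $2z_w(\vartheta_v)=-\sum_{v'\ne v}z_{v'}(\vartheta_v)$.

For (1), take $s=0$ and $z$ ramified only at the other place $v'$. As $\vartheta_v$ has norm one and infinite order, we can make $z_{v'}(\vartheta_v)\ne0$. For (2), take $s=1$ and $z$ ramified only above $v$. Then $\lambda_w(\vartheta_v)=\ell_v(\vartheta_v)\ne0$.
\end{proof}

\section{The analytic kernel}\label{s3}

\subsection{Theta--Eisenstein series and orbital integrals}\label{orb}
At a classical point, consider the weight one theta series of $\bchi^{-1}$ and the weight one Eisenstein series in $\mathrm{Ind}(\eta\nu,\nu^{-1})$. Let $\Phi_v(a_1,a_2)$ belong to the tensor product of their Kirillov models. At good places we take the spherical vector
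\begin{equation}\label{sph}
\Phi_v=\theta_v(a_1)\sum_{i+j=v(a_2)}\nu(\vpi)^{j-i}\eta(\vpi)^j,\qquad\theta_v(a)=\sum_{N\mathfrak a=(a)}\bchi^{-1}(\mathfrak a),
\end{equation}
where $i,j\ge0$ and $\mathfrak a$ is integral. At $v\in S$ we take $\Phi_v\in C_c^\infty(F_v^\times\times F_v^\times)$, which removes the constant terms. The corresponding sum of products is the weight two form
\begin{equation}\label{ker}
I(\Phi)(y)=\sum_{\xi\in F,\ 0\ll\xi\ll1}\ \prod_v\Phi_v(y(1-\xi),y\xi).
\end{equation}
We use the variables $(a_1,a_2)=(y(1-\xi),y\xi)$ and $(y,\xi)$ interchangeably.

Let $B_v\supset E_v$ be a quaternion algebra. Write $x=x_1+x_2$ with $x_1\in E_v$, $x_2\in E_v^\perp$, and put $\xi(x)=q(x_2)/q(x)$. We call $x\in B_v^\times$ \emph{regular} if $\xi(x)\ne0,1$. A value $\xi\ne0,1$ occurs exactly when $\eta_v(-\xi(1-\xi))=\varepsilon(B_v)$. Its fibre is then a torsor under $H_v=(T_v\times T_v)/F_v^\times$. We give volume one to the maximal compact subgroup of $H_v$ if $v$ splits, and to $H_v/\vpi^\Z$ otherwise. Put
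$$O(\xi,h)=\int_{\xi(x)=\xi}h(x)\,\bchi_v^{-1}(x_1)\,dx .$$
We say that functions $(h_y)_{y\in F_v^\times}$ \emph{match} $\Phi_v$ if $\Phi_v=O(\xi,h_y)$ at $\nu=1$. For $v|p$ we require this only for small $y$. At a good place, counting ideals shows that \eqref{sph} is matched by the characteristic function $h_y$ of the integral matrices with $v(\det x)=v(y)$.

If $\phi$ is a Schwartz function on $B_v\times F_v^\times$, then $h_y(x)=\phi(x,y/q(x))$ matches the vector attached to $\phi$ by the Weil representation, up to a constant. This is the local Siegel--Weil formula \cite[Proposition 6.1]{YZZ}. It identifies our kernels with those of \cite{YZZ}, twisted by $\omega\circ\det$.

\subsection{Zeta integrals}
The number $\pr(I(\Phi))$ is obtained by projecting onto $\sigma$, evaluating at $y^p=1$, and taking the coefficient of $\alpha(y_p)$ as $y_p\to0$. Rankin--Selberg unfolding gives
\begin{equation}\label{rs}
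\pr(I(\Phi))=c_0\,\Lambda(\bchi\cdot\nu\circ N)\prod_{v\in S\text{ or }v|p}R_v(\Phi_v),
\end{equation}
with $c_0\ne0$ independent of $\bchi,\nu,\Phi$. Here $R_v$ is the local version of the same functional, divided by the local $L$-factor. It is rational in unramified twists, and regular at unitary characters. For $v|p$, equivariance under the Borel subgroup shows that $R_v(\Phi_v)$ depends only on the values for small $y$, and that
\begin{equation}\label{shift}
R_v(\Phi_v(\cdot/\vpi))=\alpha_v(\vpi)^{-1}R_v(\Phi_v).
\end{equation}
The same holds for the other classical members of the family. For $v|p$ put
$$\Phi_v^\circ=\bal_v(a_1)\one_{\OO^\times}(a_1)\one_{\vpi\OO}(y).$$

\begin{lemm}\label{zeta}
\begin{enumerate}
\item If $v|p$, then $R_v(\Phi_v^\circ)=c_vZ_v^\circ(\bchi_v\cdot\nu_v\circ N)$, where $c_v$ is a nonzero constant times the value of this character at a fixed element.
\item If $v\in S$, there is $h_v\in C_c^\infty(\B_v^\times)$ with regular support such that $\Phi_v=\one_{\OO^\times}(y)O(\xi,h_v)$ satisfies $R_v(\Phi_v)\ne0$ at the origin.
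\end{enumerate}
\end{lemm}
\begin{proof}
Let $\mathrm w$ be the Weyl element and $n(x)$ the upper unipotent matrix. Let $f$ be a section of $\mathrm{Ind}(\eta\nu,\nu^{-1})$ supported on the big cell, and $\varphi(x)=f(\mathrm w^{-1}n(x))$. Its Kirillov function is $\nu^{-1}\hat\varphi$. For unitarily normalised Whittaker functions $W$ of $\sigma_v^\vee$ and $W_1$ of the theta representation $\tau$, the zeta integral is $\int\varphi(x)\beta(x)\,dx$, where
$$\beta(x)=\int_{F_v^\times}(WW_1)(a(y)\mathrm w^{-1}n(x))\,\eta\nu(y)|y|^{-1/2}\,d^\times y .$$

(1) Let $V_n\in\sigma_v^\vee$ satisfy $V_n(a(y))=\omega^{-1}\alpha(y)|y|\one_{v(y)\ge-n}$. The vectors $\mathrm wV_n$ converge to a unipotent-invariant generalised vector, which represents a nonzero multiple of the coefficient of $\alpha$. For $W=\mathrm wV_n$ and $n\to\infty$, the zeta integral becomes the Hecke integral at $1$ of $\mathrm w^{-1}\int\varphi(x)n(x)W_1\,dx$, twisted by $\omega^{-1}\alpha\eta\nu$. By the local functional equation it equals
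$$\pm\,\gamma(1,\tau\otimes\omega^{-1}\alpha\nu)^{-1}\int\Phi_v(a,-a)\,\alpha^{-1}(a)\,d^\times a .$$
For $\Phi_v^\circ$ the last integral is $\mathrm{vol}(\OO^\times)$. Since $\bchi^{-1}\cdot\omega^{-1}\circ N=\bchi^c$, the gamma factor is a constant times $\prod_{w|v}\gamma(1,\mu_w\cdot\nu\circ N)$. The inverses of these factors are the integrals in $Z_v^\circ$.

(2) Choose $W_1$ with compactly supported Kirillov function, and $W$ with $\beta(0)\ne0$. The function $\beta$ is the restriction to the big cell of a vector in a unitary principal series. So it tends to $0$ at infinity and is not constant. Hence the integral is nonzero for some $\varphi$ with $\hat\varphi(0)=0$.

After translating by some $a(y)$, we get $\Phi_v\in C_c^\infty(F_v^\times\times F_v^\times)$ with $R_v(\Phi_v)\ne0$. This number depends only on the function $\Phi_v(1-\xi,\xi)$. That function is a sum of orbital integrals of regularly supported functions on the quaternion algebras containing $E_v$. The contribution of each algebra is a toric period of a Shimizu lift, by Waldspurger's identity \cite[Lemma 5.1.1]{D1}. By Tunnell--Saito it vanishes unless the algebra is $\B_v$.
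\end{proof}

We fix these functions $h_v$, and put $h_{y,v}=\one_{\OO^\times}(y)h_v$ for $v\in S$.

\subsection{Improved $p$-adic $L$-functions}
For $v\in\Sigma$ define
$$\Phi_v^+=\nu^{-1}(a_2)\one_\OO(a_1)\one_\OO(a_2),\qquad\Phi_v^-=\eta_v(-a_1a_2)\,\nu(a_2)\one_\OO(a_1)\one_\OO(a_2),$$
and, if $v=w\bar w$ splits,
$$\Phi_v^w=\bchi_w^{-1}(a_1)\,\Phi_v^+,\qquad\Phi_v^{w\bar w}=\sum_{i=0}^{v(a_1)}\bchi_w^{-1}(a_1\vpi^{-i})\bchi_{\bar w}^{-1}(\vpi^i)\cdot\Phi_v^+ .$$
On $\X_\Omega^\epsilon$ we use $\Phi_v^{\epsilon_v}$ at non-split $v\in W-\Omega$. At $v\in\Sigma^\spl$ we use $\Phi_v^w$ or $\Phi_v^{w\bar w}$, where the superscript lists the places above $v$ outside $\Omega$. At all other $v|p$ we use $\Phi_v^\circ$.

Then \eqref{ker} is a bounded family $I_\Omega^\epsilon$ of weight $\bal$, whose classical specialisations are modular forms of a fixed tame level. Put
$$\bL_\Omega^\epsilon=\pr(I_\Omega^\epsilon),\qquad\bL_\Omega=2^{-|W^\ns-\Xi|}\sum_\epsilon\Big(\prod_w\epsilon_w\Big)\bL_\Omega^\epsilon ,$$
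and define $I_\Omega$ by the same average. If $\chi$ factors through the norm, these forms need not be cuspidal. In that case $T_v$, at a good split place of large norm, acts on the constant terms through four Eisenstein eigenvalues. We apply the quartic polynomial in $T_v$ with these roots, take $\pr$, and divide by the value of the polynomial, which is a unit at the origin.

\begin{prop}\label{analytic}
\begin{enumerate}
\item Where the weight is that of $\sigma$, we have $\bL_W=u\cdot L_p(\bchi\cdot\nu\circ N)$, with $u$ a unit at the origin.
\item For $w\in\Omega$, on $\X_{\Omega-w}^\epsilon$ we have $\bL_\Omega^\epsilon=\cE_w\bL_{\Omega-w}^\epsilon$, with $\cE_w\equiv\epsilon_w\cL_w\pmod{\fm^2}$.
\item On $\Y_\Omega$ we have $\bL_\Omega^\epsilon=\prod_w\epsilon_w\cdot\bL_\Omega$. This is zero if $|\Xi|$ is even.
\item If $\Omega\supset W^\spl$, then $\bL_\Omega(-s)=(-1)^{|\Xi|+1}\bL_\Omega(s)$.
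\end{enumerate}
\end{prop}
\begin{proof}
Part (1) follows from \eqref{rs}, Lemma \ref{zeta} and density.

For (2), let $\Phi$ and $\Phi'$ be the vectors at $v$ for $\Omega$ and $\Omega-w$. At a classical point, for small $y$, the definitions give $\Phi=\Phi'-b\,\Phi'(\cdot/\vpi)$. Here $b=(\bchi_w\nu_v)^{-1}(\vpi)$ if $v$ splits, and $b=\nu_v^{-\epsilon_v}(\vpi)$ otherwise. So $\cE_w=1-b\,\bal_v(\vpi)^{-1}$. The character occurring here is unramified, so we may compute its logarithm on $\tq_v$ and apply Lemma \ref{gs}.

For (3), let $v\in W^\ns-\Xi$. Apply the same identity to the unramified character with $\nu_v(\vpi)=X$. By \eqref{shift} and Lemma \ref{gs},
\begin{equation}\label{pm}
R_v(\Phi_v^\circ)=(1-X^{-1})R_v(\Phi_v^+)=(1-X)R_v(\Phi_v^-).
\end{equation}
So $R_v(\Phi_v^-)=-R_v(\Phi_v^+)$ at $X=1$, which proves the first assertion. Let $\B_\Xi$ be obtained from $\B$ by making it split at $\Xi$. For $\nu=1$ and small $y_p$, each local factor of $I_\Omega$ is supported on the $\xi$ which occur in $\B_{\Xi,v}$. If $|\Xi|$ is even, $\B_\Xi$ is incoherent and no $\xi\in F$ occurs everywhere.

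For (4), replace $(\nu,\epsilon)$ by $(\nu^{-1},-\epsilon)$. For small $y_p$ this multiplies $\Phi_v$ by $\eta_v(-a_1a_2)$ if $v\notin S$, and by $1=\varepsilon(\B_v)\eta_v(-a_1a_2)$ if $v\in S$. By the product formula and the incoherence of $\B$, the total factor is $(-1)^{|W^\ns|+1}$. Now average over $\epsilon$.
\end{proof}

\section{Generating series and comparison of kernels}\label{s4}

In this section and the next, $\Omega$ is stable under conjugation. We work at a classical point $(\sigma',\chi')$ of $\Y_\Omega$.

\subsection{Generating series}\label{gen}
We choose functions on $\B_{\Xi,v}^\times$ for $v|p$. Where this algebra splits, we identify it with $\mathrm{End}_{F_v}(E_v)$. An element is \emph{primitive} if it lies in $\mathrm{End}(\OO_{E,v})$ and is not divisible by $\vpi$.
\begin{itemize}
\item If $v\in W^\ns-\Xi$, let $h_y^\dagger$ be the characteristic function of $v(q(x))\in\{0,1\}$. It matches $\frac12(\Phi_v^+-\Phi_v^-)$.
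\item If $v\in\Sigma^\spl$ is not below $\Omega$, let $h_y^\dagger$ be the characteristic function of the integral $x$ with $v(q(x))=v(y)$ and one specified off-diagonal entry a unit. It matches $\Phi_v^{w\bar w}$.
\item At the other $v|p$, let $h_y^\circ(x)=\bal_v(y/q(x))\mu(x_1)$ on the primitive $x$ with $v(q(x))=v(y)$, and zero elsewhere. Here $\mu=\prod_{w|v}\mu_w$, and if $v$ splits we also require $x_1\in\OO_{E,v}^\times$.
\end{itemize}
If $v$ is unramified in $E$, then $h^\circ$ matches $\Phi_v^\circ$. If $v$ ramifies, it matches $\sum_i\rho_i\bal_v(\vpi)^i\Phi_v^\circ(\cdot/\vpi^i)$, where $\rho_i$ is the volume of the primitive $x$ with $v(q(x_1))=i$ in a fibre with $|\xi|$ large. The $\rho_i$ are $\frac14,\frac12,\frac14$ at three consecutive integers. Their sum is $1$, so this vector gives the same function $\bL_\Omega$, and we use it in place of $\Phi_v^\circ$.

Put $h_y=\bigotimes_vh_{y,v}$, and let $U$ be a small level fixing all the $h_y$. We take $U_v$ maximal, respectively Iwahori, in the first two cases above. Let $X_U$ be the Shimura curve of $\B_\Xi$ if $|\Xi|$ is even, and its finite Shimura set if $|\Xi|$ is odd. Write $[g]$ for the translate by $g$ of the CM point. With the probability measure on id\`ele classes, put
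$$D=\int\chi'(t)[t]\,dt,\qquad D'=\int\chi'^{-1}(t)[t]\,dt,\qquad\mathrm T(h)[g]=\sum_{x\bmod U}h(x)[gx].$$
Let $\mu_U=F^\times\cap U$. For a pairing $B$, define
$$Z_B(y)=[\OO_F^\times:\mu_U]^{-1}B(\mathrm T(h_y)D,D').$$
We omit $B$ when it is the standard pairing on a finite set, or $\langle\,,\rangle_{\ell\circ N}$ on a curve. In the latter case, degrees are removed by Hodge classes, and the Hodge splittings are Hecke-stable and canonical on the parts of $\sigma'$ and its dual. The function $\lim Z_B(p^{n!}y)$ is a combination of ordinary eigenforms, and $\pr(Z_B)$ denotes the coefficient of $\sigma'$.

Suppose that $G$ is the group of units of a definite quaternion algebra containing $E$, and that $m$ is a function on its finite ad\`eles with regular support at some place. Unfolding the regular orbits gives
\begin{equation}\label{unfold}
K(m):=[\OO_F^\times:\mu_U]^{-1}\iint\chi'(t_1/t_2)\sum_{\gamma\in\mu_U\backslash G}m(t_1^{-1}\gamma t_2)\,dt_1dt_2=C\sum_\xi O(\xi,m),
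\end{equation}
where $C\in\Q^\times$ is a volume depending only on $E/F$.

At the origin and for $\Omega=\emptyset$, multiplicity one gives a constant $\kappa$ such that
\begin{equation}\label{kappa}
-C^{-1}\pr(Z_B)=\kappa\,B(P,P')
\end{equation}
for every pairing $B$ that is functorial in the abelian variety. We use this for heights and for $[\,,]_w$.

\begin{lemm}\label{sym}
Heegner points satisfy $\langle P,P'\rangle_z=0$ and $[P,P']_{\bar w}(a,b)=[P,P']_w(b^c,a^c)$. The first identity also holds at the other classical points.
\end{lemm}
\begin{proof}
A lift $c$ of the conjugation acts by $[g]\mapsto[jg]$, with $j\in E_\A^\perp$. Put $B^*(x,x')=B(x'^c,x^c)$. A change of variables using $\chi^c=\chi^{-1}\cdot\omega^{-1}\circ N$ gives
$$B^*(\mathrm T(h)D,D')=B(\mathrm T(h^*)D,D'),\qquad h^*(x)=h(j^{-1}\bar xj).$$
The $\sigma$-part of $B(\mathrm T(h)D,D')$ is a multiple of the normalised product of the integrals $\int\chi_v(t)\operatorname{tr}(\pi_v(t)\pi_v(h_v))\,dt$. These are unchanged by $h\mapsto h^*$, because the anti-automorphism $x\mapsto j^{-1}\bar xj$ fixes $T$ and preserves conjugacy classes. So $B^*(P,P')=B(P,P')$. Finally $\langle\,,\rangle_z^*=-\langle\,,\rangle_z$, and $B\mapsto B^*$ exchanges the two local pairings in the statement.
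\end{proof}

\subsection{The kernel identity}
Call $(\sigma',\chi')$ \emph{generic} if $\sigma'_v$ is a principal series wherever $h^\circ$ is used, and if its local root numbers at $S$ are those of the origin. The first condition holds when $\bal_v^2\omega_v^{-1}$ is ramified at those places. The second holds in a neighbourhood of the origin, by the constancy of local signs in pure families \cite[\S2.2]{N4}.

\begin{prop}\label{ki}
If $|\Xi|$ is odd, then $\bL_\Omega=C^{-1}\pr(Z)$ at every classical point of $\Y_\Omega$. If $|\Xi|$ is even, then $\partial_s\bL_\Omega=-C^{-1}\pr(Z)$ at every generic point.
\end{prop}
\begin{proof}[Proof (to be completed in \S\ref{s5})]
The odd case is \eqref{unfold}. Suppose that $|\Xi|$ is even.

Let $\hk$ be a Hecke operator at good places with value $1$ at $\sigma'$. By strong multiplicity one, we may ask that it kill all other eigensystems in the finitely many spaces of fixed level used below. We replace it by a power when convenient. By Proposition \ref{analytic}(3), $e\hk I_\Omega^\epsilon$ vanishes at our point. Hence
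$$\partial_s\bL_\Omega=\pr(\hk^2\partial_sI_\Omega).$$
For small $y_p$, a term $\xi$ contributes to $\partial_sI_\Omega$ only if it fails to occur in $\B_\Xi$ at exactly one place $v$. Since $\Phi_v$ must depend on $s$, this place is good and inert or belongs to $W^\ns-\Xi$. For such $\xi$ the derivative of the local factor is, respectively,
\begin{equation}\label{der}
-\ell_v(\vpi)\,\theta_v(a_1)(v(a_2)+1)\one_\OO(a_2),\qquad-\ell_v(a_2)\one_\OO(a_2).
\end{equation}

The divisors $\hk\mathrm T(h_y)D$ and $\hk^{\rm t}D'$ have degree zero on each component. They are disjoint, because $h_y$ has regular support. So $\hk^2Z=\sum_vZ_v$ is a sum of local heights. For $v\nmid p$ these are intersection numbers multiplied by values of $\ell$ \cite[\S4.2]{D1}. Let $G(v)$ be the group of the definite algebra nearby to $\B_\Xi$ at $v$. We use the following facts from \cite[Theorem 7.8 and Chapter 8]{YZZ}; see also \cite[Proposition 8.3.1]{D1}.
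\begin{enumerate}
\item[(a)] If $v$ splits in $E$, the intersection numbers above $v$ vanish. This includes $v|p$.
\item[(b)] If $v$ is good and inert, then $Z_v=\hk^2K(h_y^v\otimes m_y)$ on $G(v)$. Here $m_y(x)=\ell_v(\vpi)(v(q(x_2))+1)$ on the integral $x$ with $v(q(x))=v(y)$, and $m_y=0$ elsewhere.
\item[(c)] If $v\in S$ is non-split, then $Z_v=\hk^2K(h_y^v\otimes m_y)$ on $G(v)$, with $m_y$ smooth and compactly supported.
\end{enumerate}
Their proofs use the test function at $v$, regular support at another place, and the vanishing of degrees. They impose no other condition at $p$.

In (c), the $\sigma'$-part is zero by Tunnell--Saito, so $\hk$ kills this term. In (b), the orbital integral of $m_y$ is minus the first expression in \eqref{der}. So $Z_v$ is $-C$ times the $v$-term of $\hk^2\partial_sI_\Omega$.

For $v|p$, Lemmas \ref{good}, \ref{mumford} and \ref{toric} give the same equality up to an error which tends to zero as $v(y)\to\infty$, uniformly in $y^v$. Evaluating at $p^{n!}y$ and passing to the limit proves the proposition.
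\end{proof}

\subsection{The constant}
\begin{prop}\label{constant}
If $\Lambda'(\chi)\ne0$, then at the origin $u\,Z^\dagger=\kappa\,c_EQ$.
\end{prop}
\begin{proof}
Form the real-analytic kernel $I_\infty(s)$ with $\nu=|\cdot|^s$ and the finite local data of $I_\emptyset$. For $v\in\Sigma^\ns$, Lemma \ref{zeta} and \eqref{pm} show that its local zeta integral at $s=0$ is $c_vZ_v^\dagger$. The same holds for $v\in\Sigma^\spl$, where $R_v(\Phi_v^\circ)=(1-X^{-1})^2R_v(\Phi_v^{w\bar w})$. As $\Lambda(\chi)=0$, unfolding gives
$$\partial_s\pr(I_\infty)=u\,Z^\dagger\Lambda'(\chi).$$

For small $y_p$, the $h_y$ come from a Schwartz function as in \S\ref{orb}, up to central translations which fix $D$. The kernel identity \cite[Theorem 3.21]{YZZ} holds for all Schwartz functions, and here it reads
$$\partial_s\pr(I_\infty)=-C^{-1}\pr(Z_B),\qquad B=2\langle\,,\rangle_{\rm NT}.$$
To check the constant, note that the two kernels of \cite{YZZ} are, term by term, constant multiples of $\partial_sI_\infty$ and $Z_B$. Their identity is normalised so that the terms at a good inert place agree \cite[Theorem 7.8]{YZZ}. The displayed identity has the same property, by \eqref{der} and (b) with $\ell=\log|\cdot|$.

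By \eqref{kappa} and \eqref{yzz}, the right-hand side is $\kappa\,c_E\Lambda'(\chi)Q$.
\end{proof}

\section{Local heights at $p$}\label{s5}

We keep the notation of the proof of Proposition \ref{ki}. Limits are taken as $n=v(y)\to\infty$, uniformly in $y^v$.

\subsection{Potentially good reduction}
\begin{lemm}\label{good}
If $h_v=h^\circ$ and $\sigma'_v$ is a principal series, then $Z_v(y)\to0$.
\end{lemm}
\begin{proof}
Fix $w|v$ and a sufficiently large finite Galois extension $K/E_w$. Let $D_1$, $D_2$ be disjoint divisors over a finite extension $K'/K$, in the images of $\hk$ and $\hk^{\rm t}$. Let $b(D_1,D_2)\in K'^\times\hat\otimes L$ be their local height for the tautological logarithm. It is Galois-equivariant, and it depends only on the class of $D_2$ in the generalised Jacobian with modulus $|D_1|$.

\emph{Integrality.} The operators $\hk$ and $\hk^{\rm t}$ project the Tate module to lattices $T_1$, $T_2$ in dual ordinary representations $V_1$, $V_2$. Over $K$ the quotients $V_i^-$ are unramified, and Frobenius acts by a scalar of infinite order. Kummer classes map to the torsion of $H^1(K',T_i^-)$. This is $H^0(K',V_i^-/T_i^-)$, whose exponent is bounded in terms of the residue degree of $K'$.

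So bounded multiples of the two classes come from $T_1^+$ and $T_2^+$, which are orthogonal. The integral mixed extension of these multiples then has a subquotient which is an extension of $\OO_L$ by $\OO_L(1)$. Its class is their local height for the canonical splitting; compare \cite[\S4.3]{D1}. Thus $b$ has bounded denominators on projections of divisors with bounded coefficients, as long as the residue degree is bounded.

\emph{Fields of definition.} Take $U_v=1+\vpi^mM_2(\OO)$. The function $h_{y,v}$ is a bounded combination of a bounded number of double cosets $U_vk_1a(y)k_2U_v$, and we treat one of them. Its elements $x$ are close to a matrix of rank one whose image and kernel are not $E_v$-stable. Writing $x^{-1}tx=\bar xtx/q(x)$, we see that the stabiliser of $xU_v$ in $T_v$ lies between
$$(1+\vpi^m\OO)(1+\vpi^{n+c}\OO_{E,v})\quad\text{and}\quad F_v^\times(1+\vpi^{n-c}\OO_{E,v})$$
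for a constant $c$. The same holds for $x^{-1}$.

Let $K_n$ be the compositum of $K$ with the class field of the first group and of $T\cap U^v$. Inertia at $w$ has finite index in the Galois group of this tower, so the residue degrees are bounded. We can write $\mathrm T(h_y)D=\sum_{\tau\in\Gal(K_n/E_w)}\chi'(\tau)\tau D_0$, with $D_0$ rational over $K_n$ and with bounded coefficients. The local height at $w$ is therefore
\begin{equation}\label{norm}
\ell_v\big(N_{K_n/F_v}\,b(\hk D_0,\hk^{\rm t}D')\big).
\end{equation}

\emph{Split places.} The valuation of the argument of $\ell_v$ is an intersection number \cite[Proposition 4.3.1]{D1}, which is zero by (a). Norms to $E_w$ of units of $K_n$ tend to roots of unity, by class field theory. So \eqref{norm} tends to zero.

\emph{Non-split places.} Factor the double coset as $U_vk_1a(y\vpi^{-j})U_v\cdot U_va(\vpi^j)k_2U_v$, and move the second factor to $D'$. This replaces $D'$ in \eqref{norm} by a divisor $D'_j$, and $n$ by $n-j$.

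Fix $i\ge1$. Let $K'_n$ be the compositum of $K_n$ with the extension of $E_w$ cut out by $\ell_w$ modulo $p^i$. As $\ell_v$ is ramified, it kills an element of $F_v^\times$ of nonzero valuation. A fixed power of this element is a norm from all the abelian extensions involved. So the residue degree of $K'_n$ is bounded independently of $i$ and $n$. We claim that, for $j$ large and then $n$ large,
\begin{equation}\label{claim}
D'_j=\Tr_{K'_n/K_n}\delta+p^i\delta'
\end{equation}
modulo divisors of functions equal to $1$ on the tame Hecke translates of $|D_0|$ that occur. Here $\delta$, $\delta'$ have bounded coefficients. Granting this, integrality shows that \eqref{norm} is $O(p^i)$, which proves the lemma.

Choose $j$ so that every orbit of the wild inertia of $K$ on $|D'_j|$ has size divisible by $p^i$. It suffices to prove \eqref{claim} for a difference $x'-x$ of two points in one orbit. They lie in one residue disc or annulus of a split semistable model over $K$, which we take to dominate the smooth model of maximal level at $v$. Let $t$ be a coordinate there. Wild inertia gives $|t(x')-t(x)|<|t(x)|$. Hence $x$ and $x'$ lie in the interior of a closed disc $\Delta$, defined over $K_\infty=\bigcup K_n$ and contained in that residue class.

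At maximal level, $\Delta$ maps into a closed subdisc of a Lubin--Tate disc \cite{Car}. The points of $D_0$ and their tame translates map to quasi-canonical lifts of level $n-O(1)$. The parameters of such lifts have absolute value tending to $1$ \cite{Gr}. So for large $n$ these points avoid $\Delta$.

Glue trivial line bundles on $\Delta$ and on the complement of its interior, using a function $g$ on the boundary circle with $|g-1|<1$. This defines a Galois-equivariant homomorphism from the group of such $g$ to the generalised Jacobian. The divisor $x'-x$ is the image of $g=(t-t(x'))/(t-t(x))$.

The field $K_\infty$ is deeply ramified. So $K'_\infty$ contains elements $\beta$ of trace $1$ with $|\beta|$ arbitrarily close to $1$ \cite[\S2]{CG}. If $|g-1|\le\rho<1$ and $|\beta|\le\rho^{-1/3}$, then $|g/N(1+\beta(g-1))-1|\le\rho^{4/3}$. After finitely many such steps the remaining factor is a $p^i$-th power. All of this descends to $K'_n/K_n$ for large $n$, which proves \eqref{claim}.
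\end{proof}

\subsection{Places of \v Cerednik--Drinfeld reduction}\label{cd}
We recall a description of heights in the case of split toric reduction. On points which lift to the formal tori, the canonical local height is given by the trivialisation of the Poincar\'e biextension over the product of those tori \cite[\S7.14]{N1}, \cite{IW}. For a Mumford curve, this trivialisation is the theta function \cite{Wer}.

\begin{lemm}\label{mumford}
Let $v\in W^\ns-\Xi$. On $G(v)_v=\GL_2(F_v)$, put
$$m_y(x)=\one_{v(q(x))\in\{0,1\}}\cdot\ell_v(y\xi(x))\,\one_\OO(y\xi(x)).$$
Then $Z_v(y)-\hk^2K(h_y^v\otimes m_y)\to0$, and $O(\xi,m_y)$ is minus the second expression in \eqref{der}.
\end{lemm}
\begin{proof}
The orbital integral is immediate. Let $\mathfrak H$ be the Drinfeld plane. Over $\C_p$ we have
$$X_U=G(v)\backslash(\mathfrak H\times\Z\times\B_\Xi^{v\infty,\times}/U^v),$$
and $[g]$ is the image of $(z_0,v(q(g_v)),g^v)$, where $z_0$ is fixed by $T_v$. The point $z_0$ reduces to a vertex of the tree if $v$ is inert, and to the midpoint of an edge if $v$ is ramified.

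The reductions of $\mathrm T(h_y)D$ and $D'$ on the dual graph are automorphic forms on $G(v)$. They are invariant under $\GL_2(\OO_v)$ in the inert case. In the ramified case they are invariant under the normaliser of an Iwahori subgroup, because $\chi'_v=1$. The Steinberg representation has no such vectors, so $\hk$ and $\hk^{\rm t}$ kill these reductions.

The pull-backs $\sum n_z(z)$ and $\sum n'_{z'}(z')$ of our two divisors therefore have degree zero on each fibre of the reduction map. In particular they define points of the formal tori, and
$$[\OO_F^\times:\mu_U]\,Z_v(y)=\sum_{(\mathsf v,\mathsf v')}\ \sum_{z\mapsto\mathsf v,\ z'\mapsto\mathsf v'}2\,n_zn'_{z'}\,\ell_v(z-z').$$
Here $(\mathsf v,\mathsf v')$ runs over the $G(v)$-orbits of pairs of reductions in the same tree. Each inner sum is a bounded combination of logarithms of cross-ratios. These tend to $1$ uniformly with the distance between $\mathsf v$ and $\mathsf v'$.

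If $z=gz_0$ and $z'=gxz_0$, then
$$\xi(x)=\frac{(z-z')(\bar z-\bar z')}{(z-\bar z)(z'-\bar z')} .$$
When $\mathsf v\ne\mathsf v'$, the number $-v(\xi(x))$ is their distance plus a constant. So the condition $y\xi(x)\in\OO$ truncates the outer sum at a distance tending to infinity. In each inner sum we may replace $2\ell_v(z-z')$ by $\ell_v(y\xi(x))$, since both degrees vanish. The truncated sum is then $\hk^2K(h_y^v\otimes m_y)$.
\end{proof}

\subsection{Split places of toric reduction}
\begin{lemm}\label{toric}
If $v\in\Sigma^\spl$ and $h_v=h^\dagger$, then $Z_v(y)\to0$.
\end{lemm}
\begin{proof}
Let $b_w,b_{\bar w}\in F_v^\times\hat\otimes L$ be the two local heights for the tautological logarithm. They are units by (a). Let $z$ be anticyclotomic and ramified only above $v$. The global height for $z$ is zero by Lemma \ref{sym}. Its terms at the other split places vanish by (a), and $z$ is trivial at non-split places. So $z_w(b_w)=z_w(b_{\bar w})$ for all such $z$, and $b_w=b_{\bar w}$. It therefore suffices to treat one of the two places.

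A point of Iwahori level carries an isogeny, that is, an oriented edge. Let $\mathrm W$ reverse it, and let $\Up$ sum its non-backtracking continuations. Then $\mathrm T(h_y^\dagger)=\mathrm W\Up^{n-1}$. So we must pair $\Up^i\mathrm T(h_y^v)D$ with $\mathrm W\Up^jD'$, where $i+j=n-1$, and we let both $i$ and $j$ tend to infinity.

The points of $\mathrm T(h_y^v)D$ and $D'$ are canonical lifts, defined over the completed maximal unramified extension $\breve\OO$ of $\OO_v$. At one of the two places their isogenies have \'etale reduction. On the residue discs of such points, $\Up$ is the pull-back along a map which reduces to $t\mapsto t^{q_v}$ \cite{Car}, where $q_v$ is the residue cardinality. The trace along this map sends $\breve\OO[[t]]$ into $\vpi\breve\OO[[t]]$.

Write $\hk$ as an $L$-linear combination of integral correspondences which kill the degrees on the components of the special fibre and factor through an abelian variety with split toric reduction. By the description in \S\ref{cd}, each pair of these gives an invertible analytic function $g(t,t')$ on a product of two residue discs, which computes the local height. There are no zeros or poles because the reductions are disjoint. Thus $g$ is a constant times a unit of $\breve\OO[[t,t']]$.

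The constant contributes $O(q_v^{i+j})$ to the logarithm of the height, so assume that $g$ is a unit. Its product over a fibre of $\Up^j$ is congruent to $g(t,0)^{q_v^j}$ modulo $\vpi$. The logarithm of this product is therefore $q_v^j\log g(t,0)$ plus a power series with uniformly bounded coefficients. Summing over a fibre of $\Up^i$ gives $O(q_v^j)+O(\vpi^i)$. Hence $\log b_w\to0$.
\end{proof}

This completes the proof of Proposition \ref{ki}.

\section{Formulas in families}\label{s6}

In this section $\Omega=\Xi\cup W^\spl$, and we work over $\Y=\Y_\Omega$.

\subsection{Big Heegner classes}
Let $v|p$ be a place where $\B_\Xi$ splits. Let $\mathscr I_v$ be the module of continuous functions $\varphi$ on the primitive vectors of $\OO_{E,v}$ such that $\varphi(ct)=\mu(c)\varphi(t)$ for $c\in\OO_v^\times$. The group $\GL_2(\OO_v)$ acts by $(g\varphi)(t)=\bal_v(\det g)\varphi(g^{-1}t)$. Define $\mathscr I'_v$ in the same way from $(\bal\omega^{-1},\bchi^{-1})$, which replaces $\mu$ by $\mu^c$.

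Take $U$ maximal at these places. The products $\mathscr I$, $\mathscr I'$ are local systems on $X_U$. The operator $\Up_v$ sends $[g]\otimes\varphi$ to $\sum_x[gx]\otimes(\varphi\circ x)$. Here $x$, of determinant $\vpi$, runs over the neighbouring sublattices, and $\varphi$ is extended by zero.

Let $\mathbf M$, $\mathbf M'$ be the ordinary parts of the homology of these local systems, localised at the origin. We take degree $0$ if $|\Xi|$ is odd. If $|\Xi|$ is even we take degree $1$, and twist the Galois actions by $\bchi$ and $\bchi^{-1}$.

As in \cite{H1,Fou}, ordinary homology is computed by a perfect complex compatible with specialisation. The places where $\B_\Xi$ ramifies are simply part of the fixed level. At the origin this complex has homology in a single degree. So $\mathbf M$ and $\mathbf M'$ are free, with classical fibres. By Jacquet--Langlands and density, the Hecke algebra acts through $\mathbf h$. In the even case, the Galois group algebra likewise acts through $\mathrm{End}(\mathbf V)$ before twisting. Thus $\mathbf M$ is a sum of copies of $\mathbf V\otimes\bchi$, and at $w|p$ it has a filtration with characters
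$$\mu_w(1)\ \text{ on }\mathbf M_w^+,\qquad(\mu_w^c)^{-1}\ \text{ on }\mathbf M_w^- .$$

Write $\OO_{E,v}=\OO_v[\delta]$ and $\mathfrak d=\delta-\bar\delta$. A primitive $x$ is congruent, modulo its determinant, to a map $t\mapsto t_1(t\bar t_2-\bar tt_2)/\mathfrak d$ with $t_1,t_2$ primitive. Modulo any open ideal of the coefficients, for locally constant $\varphi,\varphi'$ and small $y$, put
$$h_y^{\varphi,\varphi'}(x)=\bal_v(y/q(x))\,\varphi(t_1)\varphi'(t_2)\qquad(x\text{ primitive},\ v(q(x))=v(y)).$$
This is equivariant in both variables. Together with the functions $h$ at the other places, and Poincar\'e duality, it defines pairings $(\,,)_y$ on homology. Factoring $x$ through a neighbouring lattice gives $(a,a')_{\vpi y}=(\Up_va,a')_y$. Hence
$$\{a,a'\}=\prod_v\mu(\mathfrak d)^{-1}\bal_v(y)^{-1}\cdot(a,a')_y$$
is independent of $y$, and defines a pairing on $\mathbf M\times\mathbf M'$.

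We use the following test vectors:
$$\varphi^\circ=\mu\ \ (v\text{ non-split}),\qquad\varphi^\circ=\mu\one_{\OO_{E,v}^\times}\ \ (v\text{ split}),\qquad\varphi^w(t)=\mu_{\bar w}(t_{\bar w})\one_{\OO^\times}(t_{\bar w}).$$
The last is defined for split $w$, on the locus where $\mu_w$ is unramified. The vectors $\varphi'^\circ$, $\varphi'^w$ are defined with $\mu^c$. Since $x_1\equiv t_1\bar t_2/\mathfrak d$, we have
\begin{equation}\label{test}
h^\circ=\mu(\mathfrak d)^{-1}h^{\varphi^\circ,\varphi'^\circ},\qquad h^\dagger=h^{\varphi^w,\varphi'^w}\quad(v\in\Sigma^\spl).
\end{equation}
The second identity fixes a place $w=w(v)$ above each $v\in\Sigma^\spl$.

The cycle $\int\bchi(t)[t]\otimes\varphi\,dt$ defines a class $\cP(\varphi)$. It lies in $\mathbf M$ if $|\Xi|$ is odd, and in $H^1(E,\mathbf M)$, by the Abel--Jacobi map, if $|\Xi|$ is even. Define $\cP'(\varphi')$ similarly. Put $\cP=\cP(\varphi^\circ)$ and $\cP'=\cP'(\varphi'^\circ)$.

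In the even case, Nekov\'a\v r's extended Selmer group \cite{N2} consists of a global class together with lifts of its localisations to $H^1(E_w,\mathbf M_w^+)$, for $w|p$. There is no condition away from $p$, by purity. He attaches to $\{\,,\}$ and $\ell\circ N$ a height pairing $H$ on these groups, compatible with base change \cite[\S11.1]{N2}.

At a classical point, $H$ is the extended height \cite[\S\S11.3--11.4]{N2}; we choose its overall sign accordingly. Explicitly, on points lifted with valuation zero it is the canonical height. If $\tq_w$ denotes the period placed at $w$, then
\begin{equation}\label{ext}
H(\tq_w,P')=\ell_w(u_wP'),\qquad H(P,\tq_w)=\ell_w(u_wP),\qquad H(\tq_w,\tq_{w'})=\delta_{ww'}\,\ell_w(\tq_v).
\end{equation}

\begin{prop}\label{family}
On $\Y$ we have $\bL_\Omega=C^{-1}\{\cP,\cP'\}$ if $|\Xi|$ is odd. If $|\Xi|$ is even, $\cP$ and $\cP'$ lift canonically to the extended Selmer groups, and $\partial_s\bL_\Omega=-C^{-1}H(\cP,\cP')$. Moreover, at the origin
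\begin{equation}\label{base}
\partial_s\bL_\emptyset=\kappa\,\langle P,P'\rangle_{\ell\circ N}.
\end{equation}
\end{prop}
\begin{proof}
We first construct the lifts. The image of $\cP$ in $H^1(E_w,\mathbf M_w^-)$ vanishes at classical points, so it is torsion. We show that this group is torsion-free.

If $w\in W-\Omega$, the Galois action on $\mathbf M_w^-$ is trivial and the group is free. There we choose the lift of valuation zero. At the other places it suffices that the ideal generated by $\mu_w^c-1$ be the unit ideal or have height at least two, and the lift is then unique. It is the unit ideal if $w\notin W$. It contains two coordinates if $w\in\Xi$. If $w\in W^\spl$, the character $\mu_w^c$ is not identically trivial where it is unramified, since $\bal_v(\vpi)$ has infinite order at principal series points.

By \eqref{test}, the asserted identities specialise to those of Proposition \ref{ki} at a dense set of points. So they hold on $\Y$.

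For \eqref{base}, take $\Xi=\emptyset$, keep $\bchi=\chi$, and vary only the weights outside $\Sigma$. Use $\varphi^{w(v)}$ and $\varphi'^{w(v)}$ at $v\in\Sigma^\spl$, with lifts of valuation zero at all of $W$. The same argument, using Proposition \ref{ki} for the empty set, gives $\partial_s\bL_\emptyset=-C^{-1}\pr(Z)$ at the origin. Now apply \eqref{kappa}.
\end{proof}

\subsection{Leading terms of the classes}
In the even case, represent the Galois cohomology of $\mathbf M$ by a minimal complex of free modules over the local ring at the origin. It starts in degree $1$. So in both cases $\cP$ is a vector in a free module, compatibly with restriction, and its Taylor expansion makes sense. Put
$$\Pi=\prod_{v\in\Sigma^\spl}\cL_{w(v)},\qquad\Pi'=\prod_{v\in\Sigma^\spl}\cL_{\overline{w(v)}} .$$

\begin{lemm}\label{lead}
We have $\cP\equiv\Pi\cQ$ and $\cP'\equiv\Pi'\cQ'$ modulo $\fm^{|\Xi|+k+1}$. Here $\cQ$ and $\cQ'$ are multilinear in the $m_w$, $w\in\Xi$. They are the terms of degree $|\Xi|$ of the classes formed with $\varphi^{w(v)}$ and $\varphi'^{w(v)}$ at all $v\in\Sigma^\spl$.
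\end{lemm}
\begin{proof}
We use two relations. First, suppose that $\bal_v$ is unramified, with $v\in\Sigma$. The class of the constant function at $v$ comes from level $\GL_2(\OO_v)$. It is zero, because all classical points of this locus are Steinberg at $v$ by Lemma \ref{gs}. In particular, for $w\in\Xi$, all our classes vanish where $\mu_w$ is unramified.

Second, let $w$ be split and $\mu_w$ unramified. Then $\Up_v([t]\otimes(\varphi^w-\varphi^\circ))=[t\vpi_w]\otimes\varphi^w$, so
\begin{equation}\label{nr}
\cP(\varphi^\circ)=(1-\mu_w(\vpi)^{-1})\,\cP(\varphi^w)=\cE_w\cP(\varphi^w).
\end{equation}
Where $\mu_w$ and $\mu_{\bar w}$ are both unramified, $\varphi^w+\varphi^{\bar w}=1+\varphi^\circ$. So there $\cP(\varphi^{\bar w})=(\cE_w-1)\cP(\varphi^w)$.

Consider any class formed with $\varphi^\circ$ at $j$ places of $\Sigma^\spl$, and with some $\varphi^w$ at each of the others. We claim that, modulo $\fm^{|\Xi|+j+1}$, it equals $\cQ$ times the $j$ corresponding factors of $\Pi$, with a sign $-1$ for each $w\neq w(v)$ used.

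For $j=0$, the class lies in the product of the ideals of the coordinates $m_w$, $w\in\Xi$. So its term of degree $|\Xi|$ is multilinear and independent of the other variables. The last relation gives the signs.

For $j\ge1$, consider the terms of degree at most $|\Xi|+j$ in the difference of the two sides. By \eqref{nr} and induction, they vanish when $\mu_w$ is unramified, for each of $|\Xi|+2j$ places $w$. These conditions involve disjoint sets of coordinates, so the terms are zero. The proof for $\cP'$ is the same.
\end{proof}

\subsection{Leading terms of the improved functions}
For any $\Omega\subset W$, define a form of degree $|\Omega|+1$ by
$$\cR_\Omega=\prod_{w\in\Omega}\cL_w\cdot\langle P,P'\rangle_\lambda-\sum_{w\in\Omega}\ \prod_{w'\in\Omega-w}\cL_{w'}\cdot[P,P']_w(s\ell_w+m_w,\ s\ell_w-m_w^c).$$
At the weight of $\sigma$ we have $m_w=z_w=-m_w^c$, so $\cR_W=\cR_\lambda(P,P')$. If $\Omega\supset W^\spl$, Lemma \ref{sym} shows that $\cR_\Omega$ has the parity in $s$ given in Proposition \ref{analytic}(4).

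For $v\in\Sigma^\ns$, restrict the weight to the line $\bal_v|_{\OO^\times}=e^{x_v\ell_v}$. Let $\Delta_\Omega$ be the part of
$$\big(\text{the term of degree }|\Omega|+1\text{ of }\bL_\Omega\big)-\kappa\cR_\Omega$$
which is even in each $x_v$, $v\in\Xi$.

\begin{prop}\label{mods}
Let $\Omega=\Xi\cup W^\spl$. If $|\Xi|\ne2$, then $\Delta_\Omega\equiv0\pmod{s^2}$. If $\Xi=\{w_1,w_2\}$, there are quadratic forms $Q_1$, $Q_2$ such that
$$\Delta_\Omega\equiv s\,\Pi\,\Pi'\,\big(Q_1(m_{w_1})+Q_2(m_{w_2})\big)\pmod{s^2}.$$
\end{prop}
\begin{proof}
By parity, we need only the value at $s=0$ if $|\Xi|$ is odd, and only the derivative if $|\Xi|$ is even. These are given by Proposition \ref{family}. If $|\Xi|\ge3$, then $\cR_\Omega$ is divisible by $s^2$.

\emph{The odd case.} By Lemma \ref{lead},
\begin{equation}\label{odd}
\bL_\Omega|_\Y\equiv C^{-1}\,\Pi\,\Pi'\,\{\cQ,\cQ'\}\pmod{\fm^{2|\Xi|+2k+1}} .
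\end{equation}
This settles $|\Xi|\ge3$. Let $\Xi=\{w\}$, with $w|v$. Then $\B_\Xi$ is the definite algebra uniformising the Shimura curve of $\B$ at $v$. The fibre of $\mathbf M$ at the origin is the $\sigma$-part of the harmonic cocycles on the dual graph. The edge pairing of $[g]\otimes\varphi$ with a harmonic cocycle $c$ is the integral of $\varphi$ against the measure $dc$ on $\mathbf P^1(F_v)$.

Apply $\hk$, and write the lift of $\hk D$ to $\mathfrak H$ as $\sum n_i(z_i)$, of degree zero over each vertex. The constant terms of the translates of $\mu_w$ cancel. Their linear terms add up to the function $\tau\mapsto\sum n_im_w(\tau-z_i)$ on $\mathbf P^1(F_v)$, modulo constants. By the Manin--Drinfeld description of the Abel--Jacobi map \cite[\S2]{Das}, the pairing of $\cQ$ with $c$ is
$$\int\sum n_i\,m_w(\tau-z_i)\,dc(\tau)=m_w\big(u_w(\hk D)(c)\big).$$
The same holds for $\cQ'$, with $m_w^c$. Replacing $z_0$ by $\bar z_0$ would exchange $m_w$ and $m_w^c$, which does not affect the part even in $x_v$.

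The edge pairing is the valuation of the period pairing. The pairing $\{\,,\}$ reverses an edge, so it is minus the edge pairing. On the curve, $\mathrm T(h_v^\dagger)$ acts on the $\sigma$-part by $2$, and the operators at the other places agree by \eqref{test}. Since $[\,,]_w$ has denominator $2v(\tq_v)$, we get
$$\{\cQ,\cQ'\}=-\pr(Z_B),\qquad B=[\,,]_w(m_w,m_w^c).$$
By \eqref{kappa}, the right-hand side of \eqref{odd} is $\kappa\,\Pi\,\Pi'[P,P']_w(m_w,m_w^c)$. This is $\kappa\cR_\Omega$ at $s=0$.

\emph{The even case: lifts.} Put $n=|\Xi|+k$. If $n=0$, use \eqref{base} and Lemma \ref{sym}. Otherwise restrict to a general line in $\Y$, with parameter $\tau$, and evaluate linear forms on its tangent vector. By Lemma \ref{lead}, $\cP=\tau^n\cP_1$ with $\cP_1(0)=\Pi\cQ$.

For $w\in\Omega$, the image of $\cP_1$ in $H^1(E_w,\mathbf M_w^-)$ is torsion. So it is the coboundary of $c_w/\tau$, for some $c_w\in\mathbf M_w^-$, and its value at the origin is $-m_w^c\,c_w$. At the other places the image is zero. Hence $\tau\cP_1$ lifts to the extended Selmer group, with value $-\sum_wc_w\tq_w$ at the origin.

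The class $m_w^c\,c_w$ comes from $H^1(E_w,\mathbf M/\fm)$, so it is killed by the period. Therefore $c_w(0)=0$ if $w$ is split and $\cL_w\ne0$.

\emph{The case $|\Xi|\ge2$.} We have shown that $H(\cP,\cP')$ has order at least $2n-2$. If $|\Xi|\ge4$, this exceeds $|\Omega|$.

Let $\Xi=\{w_1,w_2\}$. By Lemma \ref{nonzero}, only $c_{w_1}$ and $c_{w_2}$ survive. The product $m_{w_1}^c\,c_{w_1}/\Pi$ is a localisation of $-\cQ$, so it is bilinear in $(m_{w_1},m_{w_2})$. Hence $c_{w_1}/\Pi$ is a linear form in $m_{w_2}$ alone. The same holds with the places exchanged, and for $\cP'$. By \eqref{ext}, the leading term of $H(\cP,\cP')$ has the asserted shape. So does $\partial_s\cR_\Omega$.

\emph{The case $\Xi=\emptyset$.} Now $\cQ$ is a Heegner class, so all $c_w(0)$ vanish and $\cP_1$ itself lifts. Its lift at the origin is $\Pi\cQ+\sum_wd_w\tq_w$ for some $d_w$. We claim that, on each copy of $\mathbf V$,
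\begin{equation}\label{dw}
d_w=-\frac{\Pi}{\cL_w}\cdot\frac{m_w(u_w\cQ)}{v(\tq_v)} ,
\end{equation}
where $\Pi/\cL_w$ is the signed product of the remaining factors.

The element $\Pi\,u_w\cQ+d_w\tq_v$ of $H^1(E_w,L(1))$ deforms to a class with coefficients in $\mu_w(1)$. So it is killed by $m_w$. This proves \eqref{dw} if $\cL_w\ne0$ on $\Y$.

By Lemma \ref{nonzero}, there remains the case where $k=1$ and $\cL_w=0$ on $\Y$. Both sides of \eqref{dw} are then linear in the tangent vector. So it suffices to treat a general line on which one of the two characters, say $\mu_w$, is unramified. On this line $\cP=\cE_w\cP(\varphi^w)$, where $\cE_w$ is nonzero and divisible by $\tau^2$. At $w$, the image of $\cP(\varphi^w)$ in $H^1(E_w,\mathbf M_w^-)$ is torsion and vanishes at the origin, so it is zero. Hence $d_w=0$, as required.

At $\bar w$, represent $\cP(\varphi^w)$ by a cocycle $(c^+,c^-)$, and let $\tilde\tq$ be the extension cocycle of $\mathbf V$. Since $c^-$ is torsion, we may take $c^-=t\,o$, where $o=(1-\mu_w^{-1})/\cE_w$ reduces to the valuation. At the origin the class is that of a point, so $t=\tau t_1+O(\tau^2)$. The cocycle condition $dc^++\tilde\tq\cup c^-=0$, taken modulo $\tau^2$, gives $t_1v(\tq_v)=m_{\bar w}(c^+(0))$. Finally $\cE_w(c^+,c^-)$ is cohomologous to $(\cE_wc^++t\tilde\tq,0)$. So $d_{\bar w}=t_1$, which is \eqref{dw}.

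The same computation applies to $\cP'$, with $m_w^c$ in place of $m_w$. Put $a_w=m_w(\tq_v)=-m_w^c(\tq_v)$. By \eqref{ext}, \eqref{test} and \eqref{kappa}, the term of degree $2k$ of $\partial_s\bL_\Omega$ is $\kappa\,\Pi\,\Pi'$ times
$$\langle P,P'\rangle_{\ell\circ N}-\sum_w\left(\frac{m_w(u_wP)\ell_w(u_wP')-\ell_w(u_wP)m_w^c(u_wP')}{a_w}+\frac{m_w(u_wP)m_w^c(u_wP')\ell_w(\tq_v)}{a_w^2}\right),$$
with the denominators cancelled formally. This expression is the derivative at $s=0$ of
$$\cR_\Omega\Big/\prod_w\cL_w=s\langle P,P'\rangle_{\ell\circ N}-\sum_w\frac{(s\ell_w+m_w)(u_wP)\,(s\ell_w-m_w^c)(u_wP')}{a_w+s\ell_w(\tq_v)},$$
which vanishes at $s=0$ by Lemma \ref{sym}. This completes the proof.
\end{proof}

\section{Proof of the main theorem}\label{s7}

For $w\in\Omega$, let $J_w^+$ be the ideal generated by the coordinates of $(m_w+s\ell_w)|_{\OO_w^\times}$. It defines the locus of Proposition \ref{analytic}(2) with $\epsilon_w=+1$. These ideals involve independent variables.

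\subsection{The order of vanishing}
\begin{prop}\label{order}
For all $\Omega$ and $\epsilon$, we have $\bL_\Omega^\epsilon\in\fm^{|\Omega|+1}$.
\end{prop}
\begin{proof}
We use induction on $\Omega$. By Proposition \ref{analytic}(2), the terms of degree at most $|\Omega|$ lie in each $J_w^+$, hence in their product. They therefore form a multilinear expression of degree $|\Omega|$, which is determined by its restriction to $s=0$.

If $|\Xi|$ is even, that restriction is zero by Proposition \ref{analytic}(3). Let $|\Xi|$ be odd. By \eqref{odd}, $\bL_{\Xi\cup W^\spl}$ has order at least $2|\Xi|+2k$ at $s=0$. For $w\in W^\spl-\Omega$, the factor $\cE_w$ has order exactly one on $\Y_\Omega$, by Lemma \ref{nonzero}. Dividing by these factors, we see that $\bL_\Omega^\epsilon|_{\Y_\Omega}$ has order at least $|\Omega|+|\Xi|>|\Omega|$.
\end{proof}

\subsection{The leading term}
Put $J_w=J_w^+$ if $w$ is split, and $J_w=(z_w,\ x_v^2-s^2)$ if $w|v$ is non-split. Then
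\begin{equation}\label{face}\Delta_\Omega\equiv\cL_w\Delta_{\Omega-w}\pmod{J_w}\qquad(w\in\Omega).
\end{equation}
For the analytic term, this follows from Propositions \ref{analytic}(2) and \ref{order}. At a non-split place, taking the even part averages the two loci $x_v=\mp s$, on which $\cE_w$ has linear term $\pm\cL_w$. For $\cR_\Omega$, on each of these loci one argument of $[P,P']_w$ is unramified, so that term vanishes.

\begin{prop}\label{final}
We have $\Delta_\Omega=0$ for every $\Omega\subset W$.
\end{prop}
\begin{proof}
We use induction on $\Xi$. If $\Xi=\{w_1,w_2\}$, then \eqref{face} and the induction hypothesis show that $\Delta_{\Xi\cup W^\spl}$ vanishes modulo $s^2$ when $m_{w_1}=0$. The product $\Pi\,\Pi'$ is nonzero there, by Lemma \ref{nonzero}. So $Q_2=0$ in Proposition \ref{mods}, and likewise $Q_1=0$. Thus, for every $\Xi$,
$$\Delta_{\Xi\cup W^\spl}\equiv0\pmod{s^2}.$$

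We now remove split places one at a time. By \eqref{face}, the congruence passes from $\Omega$ to $\Omega-w$ whenever $\cL_w\ne0$ on $\Y_{\Omega-w}$. By Lemma \ref{nonzero}(1), this reaches every $\Omega$ with non-split part $\Xi$, except for $\Omega=\emptyset$ and, when $k=1$, the two split singletons.

For these we prove vanishing directly. We have $\Delta_\emptyset=0$ by \eqref{base}, Proposition \ref{analytic}(3) and Lemma \ref{sym}. Suppose that $W^\spl=\{w,\bar w\}$. The cubic form $\Delta_{\{w,\bar w\}}$ is odd in $s$ and divisible by $s^2$, so it is a multiple of $s^3$. By \eqref{face} it vanishes on $\X_\emptyset^\epsilon$, so it is zero. Then \eqref{face} and Lemma \ref{nonzero}(2) give $\Delta_{\{w\}}=\Delta_{\{\bar w\}}=0$.

Finally we add split places back, by induction. If $\Delta_{\Omega-w}=0$ for all $w\in\Omega$, then \eqref{face} gives
$$\Delta_\Omega\in\bigcap_{w\in\Omega}J_w=\prod_{w\in\Omega}J_w .$$
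The generators of the $J_w$, together with $s$ and the coordinates at the non-exceptional places, freely generate the ring of polynomials even in the $x_v$. As $\Delta_\Omega$ has degree $|\Omega|+1$, it has degree at most one in $s$ in these variables. It is divisible by $s^2$, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Take $\Omega=W$ in Propositions \ref{order} and \ref{final}, and specialise to the weight of $\sigma$. By Proposition \ref{analytic}(1), $L_p$ vanishes to order at least $r+1$, and
$$u\cdot\mathrm d^{r+1}L_p(\chi;\lambda)=\kappa\,\cR_\lambda(P,P'),\qquad u\ne0 .$$
If $\Lambda'(\chi)\ne0$, Proposition \ref{constant} turns this into the formula of the theorem. If $\Lambda'(\chi)=0$, the Heegner points vanish, by \eqref{yzz} and the positivity of the N\'eron--Tate height. The displayed identity then shows that both sides of the formula are zero. The reductions of \S\ref{red} complete the proof.
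\end{proof}

\begin{thebibliography}{BD07}
\bibitem[BDJ]{BDJ} D. Barrera Salazar, M. Dimitrov, A. Jorza, \emph{$p$-adic $L$-functions of Hilbert cusp forms and the trivial zero conjecture}, J. Eur. Math. Soc. 24 (2022).
\bibitem[BG]{BG} F. Bergunde, L. Gehrmann, \emph{Leading terms of anticyclotomic Stickelberger elements and $p$-adic periods}, Trans. Amer. Math. Soc. 370 (2018).
\bibitem[BD98]{BD98} M. Bertolini, H. Darmon, \emph{Heegner points, $p$-adic $L$-functions, and the Cerednik--Drinfeld uniformization}, Invent. Math. 131 (1998).
\bibitem[BD07]{BD07} M. Bertolini, H. Darmon, \emph{Hida families and rational points on elliptic curves}, Invent. Math. 168 (2007).
\bibitem[BH]{BH} P. Bordignon, H. Hassan, \emph{$p$-adic higher Green functions and heights on Shimura curves}, arXiv:2612.06009.
\bibitem[BN]{BN} K. B\"uy\"ukboduk, P. Neamti, \emph{A proof of $p$-adic Gross--Zagier theorem via BDP formula}, arXiv:2604.13854.
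\bibitem[Car]{Car} H. Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. 59 (1986).
\bibitem[Cas]{Cas} F. Castella, \emph{On the exceptional specializations of big Heegner points}, J. Inst. Math. Jussieu 17 (2018).
\bibitem[CG]{CG} J. Coates, R. Greenberg, \emph{Kummer theory for abelian varieties over local fields}, Invent. Math. 124 (1996).
\bibitem[Das]{Das} S. Dasgupta, \emph{Stark--Heegner points on modular Jacobians}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).
\bibitem[D1]{D1} D. Disegni, \emph{The $p$-adic Gross--Zagier formula on Shimura curves}, Compos. Math. 153 (2017).
\bibitem[D2]{D2} D. Disegni, \emph{The $p$-adic Gross--Zagier formula on Shimura curves, II: nonsplit primes}, J. Inst. Math. Jussieu 22 (2023); corrigendum, 2024.
\bibitem[D3]{D3} D. Disegni, \emph{The universal $p$-adic Gross--Zagier formula}, Invent. Math. 230 (2022); correction, Invent. Math. 243 (2026).
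\bibitem[D4]{D4} D. Disegni, \emph{On the $p$-adic Birch and Swinnerton-Dyer conjecture for elliptic curves over number fields}, Kyoto J. Math. 60 (2020).
\bibitem[Fou]{Fou} O. Fouquet, \emph{Dihedral Iwasawa theory of nearly ordinary quaternionic automorphic forms}, Compos. Math. 149 (2013).
\bibitem[GS]{GS} R. Greenberg, G. Stevens, \emph{$p$-adic $L$-functions and $p$-adic periods of modular forms}, Invent. Math. 111 (1993).
\bibitem[Gr]{Gr} B. Gross, \emph{On canonical and quasi-canonical liftings}, Invent. Math. 84 (1986).
\bibitem[HM]{HM} V. Hern\'andez, S. Molina, \emph{Plectic points and Hida--Rankin $p$-adic $L$-functions}, arXiv:2202.12573.
\bibitem[H1]{H1} H. Hida, \emph{On nearly ordinary Hecke algebras for $\GL(2)$ over totally real fields}, Adv. Stud. Pure Math. 17 (1989).
\bibitem[H2]{H2} H. Hida, \emph{Nearly ordinary Hecke algebras and Galois representations of several variables}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.
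\bibitem[H3]{H3} H. Hida, \emph{On $p$-adic $L$-functions of $\GL(2)\times\GL(2)$ over totally real fields}, Ann. Inst. Fourier 41 (1991).
\bibitem[How]{How} B. Howard, \emph{Variation of Heegner points in Hida families}, Invent. Math. 167 (2007).
\bibitem[IW]{IW} A. Iovita, A. Werner, \emph{$p$-adic height pairings on abelian varieties with semistable ordinary reduction}, J. Reine Angew. Math. 564 (2003).
\bibitem[Jac]{Jac} H. Jacquet, \emph{Sur un r\'esultat de Waldspurger}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).
\bibitem[Kob]{Kob} S. Kobayashi, \emph{The $p$-adic Gross--Zagier formula for elliptic curves at supersingular primes}, Invent. Math. 191 (2013).
\bibitem[MTT]{MTT} B. Mazur, J. Tate, J. Teitelbaum, \emph{On $p$-adic analogues of the conjectures of Birch and Swinnerton-Dyer}, Invent. Math. 84 (1986).
\bibitem[Mol]{Mol} S. Molina Blanco, \emph{Anticyclotomic $p$-adic $L$-functions and the exceptional zero phenomenon}, Trans. Amer. Math. Soc. 372 (2019).
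\bibitem[N1]{N1} J. Nekov\'a\v r, \emph{On $p$-adic height pairings}, S\'eminaire de Th\'eorie des Nombres, Paris 1990--91, Progr. Math. 108 (1993).
\bibitem[N2]{N2} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
\bibitem[N3]{N3} J. Nekov\'a\v r, \emph{The Euler system method for CM points on Shimura curves}, in $L$-functions and Galois representations, London Math. Soc. Lecture Note Ser. 320 (2007).
\bibitem[N4]{N4} J. Nekov\'a\v r, \emph{On the parity of ranks of Selmer groups III}, Doc. Math. 12 (2007).
\bibitem[PR]{PR} B. Perrin-Riou, \emph{Points de Heegner et d\'eriv\'ees de fonctions $L$ $p$-adiques}, Invent. Math. 89 (1987).
\bibitem[Sp]{Sp} M. Spie\ss, \emph{On special zeros of $p$-adic $L$-functions of Hilbert modular forms}, Invent. Math. 196 (2014).
\bibitem[Ven]{Ven} R. Venerucci, \emph{Exceptional zero formulae and a conjecture of Perrin-Riou}, Invent. Math. 203 (2016).
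\bibitem[Wer]{Wer} A. Werner, \emph{Local heights on Mumford curves}, Math. Ann. 306 (1996).
\bibitem[YZZ]{YZZ} X. Yuan, S.-W. Zhang, W. Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Stud. 184, Princeton Univ. Press, 2013.
\end{thebibliography}

\end{document}
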